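\documentclass[a4paper,twoside]{article}
\usepackage{a4,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{problem}[thm]{Open problem}
\renewcommand{\theenumi}{\textup{(\alph{enumi})}}
\renewcommand{\labelenumi}{\theenumi}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\interior}{int}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Ch}{\widehat{\mathbf{C}}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Dg}{\mathcal{D}}
\newcommand{\Om}{\Omega}
\newcommand{\ga}{\gamma}
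\newcommand{\eps}{\varepsilon}
\newcommand{\setm}{\setminus}
\newcommand{\clB}{\overline{B}}
\newcommand{\imp}{\ensuremath{\Rightarrow} }
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Countably crossing curves, and characterizations of conformal weldings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small {\bf Abstract}.
We show that an orientation-preserving circle homeomorphism $h$ is a conformal
welding if and only if every point has zero capacity with respect to the
continuous functions $\phi$ for which both $\phi$ and $\phi\circ h^{-1}$ belong
to $H^{1/2}$. An equivalent condition is given using curves which meet the seam
of the glued sphere in a countable set. It follows that being a conformal
welding is a local property.}

\bigskip

\noindent{\small \emph{Key words and phrases}:
Analytic set, capacity, characterization, conformal welding,
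Douglas integral, lower semicontinuous metric, modulus of curve families, plan.}

\section{Introduction}

Let $\D$ be the unit disc, $\D^*$ its exterior in the Riemann sphere $\Ch$, and
$h$ an orientation-preserving homeomorphism of the unit circle $\T$. Gluing the
two closed discs by means of $h$ gives a topological sphere $S$, which has a
conformal structure outside the seam $K$. The homeomorphism $h$ is a
\emph{conformal welding} if this structure can be realized on $\Ch$, i.e.\ if
there are conformal maps $f$ and $g$ of $\D$ and $\D^*$ onto the two sides of a
Jordan curve such that $f=g\circ h$ on $\T$.

Quasisymmetric homeomorphisms are conformal weldings, by Pfluger~\cite{Pf}.
Sufficient conditions allowing the distortion to degenerate in a controlled way
are due to Lehto~\cite{Le}, Vainio~\cite{Va} and David~\cite{Da}; see also
Astala--Jones--Kupiainen--Saksman~\cite{AJKS}. At the other extreme,
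Bishop~\cite{Bi07} showed by different methods that log-singular homeomorphisms
are conformal weldings; see Rodriguez~\cite{Ro} for recent refinements. In
between there are homeomorphisms which are not. In the example of
Oikawa~\cite{Oi}, $h$ is given near one point by $t^a$ for $t\ge0$ and by
$-|t|^b$ for $t<0$, with $a\ne b$.

It is an old problem to characterize conformal weldings among all circle
homeomorphisms. Bishop~\cite{Bi26} singles it out, together with the
characterization of conformally removable sets, as having been open for nearly a
century. For removability, a characterization in terms of modulus was recently
obtained by Ntalampekos~\cite{Nt26}. We shall give one for weldings. To state it,
recall that the \emph{Douglas integral}
\[
  \Dg(\phi)=\frac1{2\pi}\int_\T\int_\T
  \frac{|\phi(x)-\phi(y)|^2}{|x-y|^2}\,|dx|\,|dy|
\]
is the Dirichlet integral of the harmonic extension of $\phi$.

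\begin{thm}\label{thm-main}
An orientation-preserving homeomorphism $h:\T\to\T$ is a conformal welding if and
only if, for every $x\in\T$ and every open arc $I\ni x$,
\begin{equation}\label{eq-cap}
  \inf_\phi\bigl(\Dg(\phi)+\Dg(\phi\circ h^{-1})\bigr)=0,
\end{equation}
where the infimum is taken over all continuous $\phi:\T\to\mathbf{R}$ such that
$\phi(x)=1$ and $\phi=0$ outside $I$.
\end{thm}

The necessity of \eqref{eq-cap} is elementary. The content of the theorem is its
sufficiency: if $h$ cannot be welded then, as in Oikawa's example, there is an
obstruction at a single point. The condition is potential-theoretic, and no
uniformity in $x$ is required. In particular we obtain the following result.

\begin{cor}\label{cor-local}
Assume that every point of $\T$ lies in an open arc on which $h$ agrees with some
conformal welding. Then $h$ is a conformal welding.
\end{cor}

This is clear when the local weldings are unique, since they then form an atlas.
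In general two local weldings need not be conformally compatible on the overlap.

Theorem~\ref{thm-main} can also be expressed using curves. We call a curve in $S$
\emph{countably crossing} if its trace meets $K$ in an at most countable set. Let
$\Gamma(x,r,U)$ be the family of all such curves from $\clB(x,r)$ to $S\setm U$.
Its modulus is computed in the two discs, see Section~\ref{sect-prelim}.

\begin{thm}\label{thm-mod}
An orientation-preserving homeomorphism $h:\T\to\T$ is a conformal welding if and
only if
\begin{equation}\label{eq-mod}
  \lim_{r\to0}\Mod\Gamma(x,r,U)=0
  \quad\text{for every $x\in K$ and every open $U\ni x$}.
\end{equation}
\end{thm}

Conditions like \eqref{eq-mod} appear in the uniformization of metric surfaces
of locally finite area, see Rajala~\cite{Ra} and Ntalampekos--Romney~\cite{NR}.
Those results do not apply directly here, since $S$ comes with no such metric.

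Our starting point is the argument by which
Bj\"orn--Bj\"orn--Mal\'y~\cite[Theorem~1.1]{BBM} showed that $p$-path open sets
are quasiopen. They turn information about curves into a Sobolev function by
taking an infimum of line integrals, and control this function at an individual
point by concatenating infinitely many cheap curves into a single one. Countably
crossing curves are closed under such concatenations. This lets us produce
continuous functions on $S$ from modulus estimates. By duality we then obtain
measures on curves which serve as conjugates of harmonic functions. Two
independent curves drawn from these measures almost surely do not meet on $K$,
and this is what makes it possible to put a suitable conformal structure near the
seam.

Countably crossing curves were introduced, for subsets of $\mathbf{R}^n$, by
Ntalampekos~\cite{Nt24}. Their connection with continuous Sobolev functions in
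that setting is the subject of \cite{Nt24} and~\cite{Nt26}, and
Proposition~\ref{prop-ext} below is a counterpart on $S$. In its proof we also
use the penalization outside compact sets from
Eriksson-Bique--Poggi-Corradini~\cite{EP}. Defining a conjugate function by
counting the curves on one side of a point is in the spirit of Rajala~\cite{Ra},
and the choice of conformal structure in Section~\ref{sect-approx} follows the
$\eps$-conformal parametrizations of Morrey~\cite{Mo}.

We fix the notation in Section~\ref{sect-prelim}. Continuous functions are
constructed in Section~\ref{sect-cont}, conjugates in Section~\ref{sect-flux} and
approximate weldings in Section~\ref{sect-approx}. The results stated above are
proved in Section~\ref{sect-proof}, which ends with an example and an open
problem.

\section{Notation and preliminaries}
\label{sect-prelim}

The sphere $S$ is obtained by identifying $x\in\partial\D$ with
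$h(x)\in\partial\D^*$. We write $\Om_+=\D$, $\Om_-=\D^*$ and
$\Om=\Om_+\cup\Om_-=S\setm K$. Thus $h$ is a conformal welding if and only if
there is a homeomorphism $S\to\Ch$ which is conformal in $\Om$.

The \emph{disc coordinate} is $z$ in $\Om_+$ and $1/z$ in $\Om_-$. Length $ds$,
area $dA$, gradients and the Hardy--Littlewood maximal operator $M$ are the
Euclidean ones in these coordinates, and $K$ carries neither length nor area. We
let $L^2=L^2(\Om,dA)$. Gradients are regarded as complex numbers, so that the
Cauchy--Riemann equations for $u+iv$ read $\nabla v=i\nabla u$. The closed collar
$N_t$ consists of $K$ and the points whose disc coordinate has modulus at least
$1-t$.

By the Rad\'o--Kneser--Choquet theorem, $h$ extends to a homeomorphism of
$\overline{\D^*}$ which is a diffeomorphism of $\D^*$. We use this extension to
identify $S$ with a round sphere, and $K$ with $\T$. This gives $S$ a smooth
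structure extending that of $\Om$, an auxiliary Riemannian metric $g_0$, and
polar coordinates. Balls and diameters in $S$ refer to $g_0$. A \emph{box} is a
set
\[
  Q=\{se^{i\theta}:|s-1|\le b \text{ and } \theta'\le\theta\le\theta''\},
  \quad 0<b<1,\ 0<\theta''-\theta'<\pi .
\]

Let $\E(w,G)=\int_{G\cap\Om}|\nabla w|^2\,dA$ and $\E(w)=\E(w,S)$. The space $\A$
consists of all continuous real-valued functions on $S$ which belong to
$W^{1,2}(\Om)$. It is separable in the norm
\[
  \|w\|=\sup_S|w|+\E(w)^{1/2}.
\]

We shall need a mollification which does not move the seam. Let $0<r<\frac14$.
For $|y|\le1$, the formula $\Phi_y(z)=z+r(1-|z|^2)y$, in the disc coordinates,
defines a homeomorphism of $S$ which fixes $K$ pointwise. Fix a smooth
probability density $\omega$ supported in the unit disc and put
\[
  T_r\xi=\int(\xi\circ\Phi_y)\,\omega(y)\,dy
\]
for bounded Borel functions $\xi$ on $S$. For $z\in\Om$, let $B_z$ be the closed
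disc with centre $z$ and radius $r(1-|z|^2)$ in the disc coordinate. The
following facts are immediate from the definition, as $\Phi_y$ tends to the
identity in $C^1$ on each closed disc when $r\to0$.
\begin{itemize}
\item[(T1)] $T_r\xi$ is smooth in $\Om$, with local bounds for its gradient
  depending only on $r$ and $\sup|\xi|$. If $\xi$ is constant near $x\in K$, then
  so is $T_r\xi$.
\item[(T2)] If $\xi$ has bounded variation near $B_z$, then
  $|\nabla T_r\xi(z)|\le C|D\xi|(B_z)/|B_z|$.
\item[(T3)] If $U\Subset G$ are open and $w\in W^{1,2}(G\cap\Om)$, then
  $\E(T_rw-w,U)\to0$ as $r\to0$. If $w\in\A$, then $\|T_rw-w\|\to0$.
\end{itemize}
In view of (T3) we can fix a countable dense set $\A_0\subset\A$ consisting of
functions which are smooth in $\Om$.

A \emph{curve} is a continuous map $\ga:[0,1]\to S$ whose trace, also denoted
by $\ga$, has finite one-dimensional Hausdorff measure in $\Om$. The measure $ds$
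on $\ga$ is this Hausdorff measure restricted to $\ga\cap\Om$. An \emph{arc} is an
injective curve, and $\tau_\ga$ is its unit tangent. A curve with distinct end
points contains an arc with the same end points. For a family $\Gamma$ of curves,
$\Mod\Gamma$ is the infimum of $\int\rho^2\,dA$ over all Borel $\rho\ge0$ such
that $\int_\ga\rho\,ds\ge1$ for all $\ga\in\Gamma$. We write
$[w]_\ga=w(\ga(1))-w(\ga(0))$.

\begin{lemma}\label{lem-ftc}
Let $w\in\A_0$ and let $\ga$ be an arc such that $w(\ga\cap K)$ has zero Lebesgue
measure. Then $|[w]_\ga|\le\int_\ga|\nabla w|\,ds$. If the right-hand side is
finite, then $[w]_\ga=\int_\ga\langle\nabla w,\tau_\ga\rangle\,ds$.
\end{lemma}

\begin{proof}
Up to a null set, the interval $w(\ga)$ is covered by the images of the
components of $\ga\cap\Om$. This gives the inequality. Applying it to all
subarcs, we see that $w\circ\ga$ has bounded variation and that its variation
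measure does not charge $\ga^{-1}(K)$. It remains to sum over the components of
$\ga^{-1}(\Om)$.
\end{proof}

\section{From curves to continuous functions}
\label{sect-cont}

The aim of this section is the following extension result.

\begin{prop}\label{prop-ext}
Assume that \eqref{eq-mod} holds. Let $X$ be either $S$ or a box, let
$A\subset X$ be closed and let $P$ be continuous on $A$. Assume that
$0\le\rho\in L^2$ is a Borel function such that
$|[P]_\ga|\le\int_\ga\rho\,ds$ for all countably crossing curves in $X$ with both
end points in $A$.

Then for every $\eps>0$, the function $P$ has a continuous extension $w$ to $X$
such that $w\in W^{1,2}(\Om\cap\interior X)$ and
$\E(w,X)^{1/2}\le\|\rho\|_{L^2}+\eps$.
\end{prop}

We first make sure that cheap curves are small.

\begin{lemma}\label{lem-rho0}
Assume that \eqref{eq-mod} holds. Then there is a Borel function
$1\le\rho_0\in L^2$ such that $\diam\ga_k\to0$ whenever $\ga_k$ are countably
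crossing curves with $\int_{\ga_k}\rho_0\,ds\to0$.
\end{lemma}

\begin{proof}
For each $m$, cover $K$ by finitely many balls $B(x_j,r_j)$ for which
$\Gamma(x_j,r_j,B(x_j,1/m))$ has an admissible function in $L^2$, and let
$\sigma_m$ be the sum of these functions. Put $\rho_0=1+\sum_m c_m\sigma_m$,
where $c_m>0$ are so small that $\rho_0\in L^2$. Consider a countably crossing
curve $\ga$ with $\diam\ga>2/m$. If it meets one of the balls, then
$\int_\ga\rho_0\,ds\ge c_m$. Otherwise it lies in a compact subset of $\Om$
depending only on $m$, and its length is bounded from below in terms of $m$.
\end{proof}

By a \emph{weight} we mean a Borel function $\rho\in L^2$ such that
$\rho\ge c\rho_0$ for some $c>0$. Fix $X$ and $L>\osc_AP$. For a weight $\rho$
and $x,y\in X$, let
\[
  d_\rho(x,y)=\min\biggl\{L,\inf_\ga\int_\ga\rho\,ds\biggr\},
\]
where the infimum is taken over all countably crossing curves in $X$ from $x$
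to~$y$. By Lemma~\ref{lem-rho0}, $d_\rho$ is a metric. A limit of countably
crossing curves need not be countably crossing, so the usual compactness argument
for lower semicontinuity is not available. We use concatenation instead.

\begin{lemma}\label{lem-lsc}
For every weight $\rho$ and every $\eps>0$ there is a weight $\rho'\ge\rho$ such
that $\|\rho'-\rho\|_{L^2}<\eps$ and
\[
  d_\rho(x,y)\le\liminf_{k\to\infty}d_{\rho'}(x_k,y_k)
\]
whenever $x_k\to x$ and $y_k\to y$ in the topology of $X$.
\end{lemma}

\begin{proof}
Choose compact sets $C_1\subset C_2\subset\dots\subset\Om\cap\interior X$ such
that $M\rho$ is bounded on each $C_j$ and
$\|\rho\chi_{X\setm C_j}\|_{L^2}<2^{-j}\eps$. If $z,z'\in C_j$ are close enough,
then averaging over the broken segments $[z,\zeta]\cup[\zeta,z']$ with
$|\zeta-z|<|z-z'|$ gives
\[
  d_\rho(z,z')\le C|z-z'|(M\rho(z)+M\rho(z')).
\]
Hence $C_j$ is totally bounded with respect to $d_\rho$. Let
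$\rho'=\rho+\sum_j\rho\chi_{X\setm C_j}$.

We may assume that $x\ne y$ and that $\lim_k d_{\rho'}(x_k,y_k)$ exists and is
less than~$L$. For large $k$, let $\ga_k$ be a countably crossing curve in $X$
from $x_k$ to $y_k$ with $\int_{\ga_k}\rho'\,ds<L$. Then
$\int_{\ga_k\setm C_j}\rho\,ds\le L/j$, while $\int_{\ga_k}\rho\,ds\ge c>0$ by
Lemma~\ref{lem-rho0}. So if $j>L/c$, then $\ga_k$ meets $C_j$, and its initial
part shows that $x_k$ is within $d_\rho$-distance $L/j$ from $C_j$. Consequently
$\{x_k\}_k$ is totally bounded with respect to $d_\rho$.

After passing to a subsequence we can thus join $x_k$ to $x_{k+1}$ by a countably
crossing curve $\ga'_k$ in $X$ with $\int_{\ga'_k}\rho\,ds<2^{-k}$. Since
$\diam\ga'_k\to0$, the concatenation of $\ga'_k,\ga'_{k+1},\dots$, completed by
the point $x$, is a curve from $x_k$ to~$x$. It is countably crossing, and so
$d_\rho(x_k,x)\le2^{1-k}$. In the same way, $d_\rho(y_k,y)\to0$ along a further
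subsequence. As $d_\rho\le d_{\rho'}$, the triangle inequality concludes the
proof.
\end{proof}

We also need the following result from Matou\v{s}kov\'a~\cite{Ma}.

\begin{thm}\label{thm-Mat}
Let $X$ be a compact Hausdorff space, $A\subset X$ be closed and $d$ be a metric
on $X$ which is lower semicontinuous on $X\times X$. Then every continuous
function on $A$ which is $1$-Lipschitz with respect to $d$ has a continuous
extension to $X$ which is $1$-Lipschitz with respect to $d$.
\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop-ext}]
Let $\rho_1=\rho+c\rho_0$ with a small $c>0$. Using Lemma~\ref{lem-lsc}
repeatedly, we find weights $\rho_{j+1}=\rho_j'$ whose increasing limit
$\rho_\infty$ satisfies $\|\rho_\infty-\rho\|_{L^2}<\eps$. The metric
$d=\sup_jd_{\rho_j}$ is lower semicontinuous, since for every $j$,
\[
  d_{\rho_j}(x,y)\le\liminf_{k\to\infty}d_{\rho_{j+1}}(x_k,y_k)
  \le\liminf_{k\to\infty}d(x_k,y_k)
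\]
if $x_k\to x$ and $y_k\to y$. By assumption, $P$ is $1$-Lipschitz with respect to
$d_{\rho_1}\le d$. Let $w$ be the extension provided by Theorem~\ref{thm-Mat}. As
$d\le d_{\rho_\infty}$, we have $|[w]_\ga|\le\int_\ga\rho_\infty\,ds$ for every
segment $\ga$ in $\Om\cap\interior X$. Hence $w\in W^{1,2}(\Om\cap\interior X)$
and $|\nabla w|\le\rho_\infty$ a.e.\ therein.
\end{proof}

We can now compare the conditions in Theorems~\ref{thm-main} and~\ref{thm-mod}.

\begin{prop}\label{prop-cond}
Consider the following statements\/\textup{:}
\begin{enumerate}
\item\label{c-weld} $h$ is a conformal welding\/\textup{;}
\item\label{c-cap} \eqref{eq-cap} holds for all $x\in\T$ and all open arcs
  $I\ni x$\textup{;}
\item\label{c-cut} for every $x\in K$, every open $U\ni x$ and every $\eps>0$,
  there is $\phi\in\A$, supported in $U$, such that $0\le\phi\le1$, $\phi=1$ near
  $x$ and $\E(\phi)<\eps$\textup{;}
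\item\label{c-mod} \eqref{eq-mod} holds.
\end{enumerate}
Then \ref{c-weld} \imp \ref{c-cap} \imp \ref{c-cut} $\Leftrightarrow$ \ref{c-mod}.
\end{prop}

\begin{proof}
\ref{c-weld} \imp \ref{c-cap}
Let $f=g\circ h$ be as in the introduction. There are Lipschitz functions $\psi$
on $\Ch$ with $\psi(f(x))=1$ which have arbitrarily small support and Dirichlet
integral. For $\phi=\psi\circ f|_\T$ we have $\phi\circ h^{-1}=\psi\circ g|_\T$.
By the Dirichlet principle and conformal invariance,
$\Dg(\phi)+\Dg(\phi\circ h^{-1})\le\int|\nabla\psi|^2$.

\ref{c-cap} \imp \ref{c-cut}
Choose a short arc $I\ni x$ with $\bar I\subset U$. On each of the two closed
discs, fix a function $\vartheta_\pm$ which is Lipschitz in the disc coordinate,
is supported in $U$ and equals $1$ on $\bar I\subset K$. Let $\phi$ be admissible
in \eqref{eq-cap}, and let $w_\pm$ be the harmonic extensions of $\phi$ and
$\phi\circ h^{-1}$ to $\Om_\pm$. The functions $\vartheta_\pm w_\pm$ together
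define $w\in\A$ with $w(x)=1$. Since $\phi$ vanishes on a fixed arc, the
Poincar\'e inequality yields $\E(w)\le C(\Dg(\phi)+\Dg(\phi\circ h^{-1}))$, with
$C$ independent of $\phi$. Now truncate $2w$ at the levels $0$ and $1$.

\ref{c-cut} \imp \ref{c-mod}
Let $\phi$ be as in \ref{c-cut} and take $w\in\A_0$ close to $2\phi$. By
Lemma~\ref{lem-ftc}, $|\nabla w|$ is admissible for $\Gamma(x,r,U)$ when $r$ is
small.

\ref{c-mod} \imp \ref{c-cut}
Let $x\in U'\Subset U$ with $U'$ open, and let $r$ be small. Apply
Proposition~\ref{prop-ext} with $X=S$, $A=\clB(x,r)\cup(S\setm U')$ and
$P=\chi_{\clB(x,r)}$, and truncate.
\end{proof}

\section{Plans and conjugate functions}
\label{sect-flux}

In this section and the next we assume that \eqref{eq-mod} holds. Countable
compact sets do not form a Borel family, so for the duality argument below we
enlarge this class slightly.

\begin{deff}\label{def-negl}
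A compact set $C\subset K$ is \emph{negligible} if $w(C)$ has zero Lebesgue
measure for every $w\in\A_0$, and there are functions $w_j\in\A_0$ such that
$w_j>1$ on $C$ and $w_j\to0$ in $W^{1,2}(\Om)$.
\end{deff}

Negligible sets form a $G_\delta$ subset of the space of compact subsets of $K$.
Every countable compact set $C=\{x_1,x_2,\dots\}\subset K$ is negligible. Indeed,
Proposition~\ref{prop-cond}\,\ref{c-cut} provides $\phi_j\ge0$ with $\phi_j=1$
near $x_j$ and $\|\phi_j\|_{W^{1,2}(\Om)}<2^{-j}\eps$. By compactness, a finite
sum of the functions $2\phi_j$ is at least $2$ on $C$, and this sum can be
approximated from $\A_0$.

Let $Q$ be a box. We denote by $\Gamma(Q)$ the set of all arcs $\ga$ in $Q$ which
have both end points on $\partial Q$, are not contained in $K$, and for which
$\ga\cap K$ is negligible. It is a Borel subset of $C([0,1],Q)$. A \emph{plan} in
$Q$ is a finite nonzero Borel measure $\pi$ on $\Gamma(Q)$ for which there is
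$\beta\in L^2$, called its \emph{barycentre}, such that
\[
  \int\!\!\int_\ga\rho\,ds\,d\pi(\ga)=\int\rho\beta\,dA
  \quad\text{for all Borel }\rho\ge0 .
\]
Similarly, the average of the vector measures $\tau_\ga\,ds$ with respect to
$\pi$ is $\vec\beta\,dA$, for some vector field $\vec\beta$ with
$|\vec\beta|\le\beta$.

\begin{lemma}\label{lem-plan}
Let $\pi$ be a plan in $Q$.
\begin{enumerate}
\item\label{p-avoid} If $C$ is negligible, then $\pi$-a.e.\ arc avoids $C$.
\item\label{p-div} If $w\in\A$, then
  $\int\langle\vec\beta,\nabla w\rangle\,dA=\int[w]_\ga\,d\pi(\ga)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{p-avoid}
Let $w_j$ be as in Definition~\ref{def-negl}. Since $\beta\in L^2$, along a
subsequence we have $\int_\ga(|w_j|+|\nabla w_j|)\,ds\to0$ for $\pi$-a.e.\ $\ga$.
For such $\ga$, Lemma~\ref{lem-ftc} gives $\osc_\ga w_j\to0$. As $\ga$ has
positive length, $w_j\to0$ uniformly on $\ga$, and so $\ga\cap C=\varnothing$.

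\ref{p-div}
For $w\in\A_0$ this follows from Lemma~\ref{lem-ftc}, and both sides are
continuous on $\A$.
\end{proof}

Fix an orientation-preserving homeomorphism of $S$ onto $\Ch$ which maps $Q$ onto
the closed unit disc. In this chart, prolong each $\ga\in\Gamma(Q)$ radially to
$\infty$ at both ends. This gives a Jordan curve, and we let $L_\ga\subset S$ be
the domain on its left. By Green's formula, $D\chi_{L_\ga}=i\tau_\ga\,ds$ in
$\Om\cap\interior Q$. Hence
\begin{equation}\label{eq-vpi}
  v_\pi:=\int\chi_{L_\ga}\,d\pi(\ga)
  \quad\text{satisfies}\quad
  \nabla v_\pi=i\vec\beta\quad\text{in }\Om\cap\interior Q .
\end{equation}

\begin{deff}
A \emph{flux function} on an open set $U$ is a function $v=T_rv_\pi$, where $\pi$
is a plan in a box $Q$ and $r$ is so small that
$\Phi_y(\overline U)\subset\interior Q$ for all $|y|\le1$.
\end{deff}

Such a function is continuous on $\overline U$. At points of $K$ this follows
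from (T1), Lemma~\ref{lem-plan}\,\ref{p-avoid} and dominated convergence.

Given $P\in\A$ and a box $Q$, let $\A(P,Q)$ be the set of all $w\in\A$ which
agree with $P$ outside $\interior Q$. By the parallelogram law and the Poincar\'e
inequality, all sequences minimizing $\E(\,\cdot\,,Q)$ in $\A(P,Q)$ converge in
$W^{1,2}(\Om)$ to the same function $u$. We call it the \emph{solution in $Q$
with data $P$}. It is harmonic in $\Om\cap\interior Q$, but is not known to be
continuous on $S$. Its conjugate can nevertheless be approximated by flux
functions.

\begin{prop}\label{prop-conj}
Let $u$ be the solution in $Q$ with data $P$, and assume that $\E(u,Q)>0$. Then
for every open $U\Subset\interior Q$ and every $\delta>0$ there is a flux
function $v$ on $U$ such that $\|\nabla v-i\nabla u\|_{L^2(U)}<\delta$.
\end{prop}

We use the following case of the duality theorem in
Ambrosio--Di Marino--Savar\'e~\cite[Theorem~5.1]{ADS}.

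\begin{thm}\label{thm-ADS}
Let $m$ be a finite Borel measure on a compact metric space, and let $\Sigma$ be
a set of finite Borel measures on this space which is analytic in the weak
topology. Let $0<\lambda'<\lambda$, and assume that $\int\rho^2\,dm\ge\lambda$
for every Borel $\rho\ge0$ such that $\int\rho\,d\mu\ge1$ for all $\mu\in\Sigma$.
Then there is a probability measure $\nu$, concentrated on $\Sigma$, such that
$\int\mu\,d\nu(\mu)=\beta_0m$ with $\int\beta_0^2\,dm\le1/\lambda'$.
\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop-conj}]
Put $\lambda=\E(u,Q)$. For $\ga\in\Gamma(Q)$ with $[P]_\ga>0$, let $\mu_\ga$ be
the measure $ds/[P]_\ga$ on $\ga$. The map $\ga\mapsto\mu_\ga$ is Borel, so its
image $\Sigma$ is analytic.

Assume that $\int\rho\,d\mu\ge1$ for all $\mu\in\Sigma$, where $0\le\rho\in L^2$
is Borel. Every countably crossing arc in $Q$ with end points on $\partial Q$
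belongs to $\Gamma(Q)$. Thus Proposition~\ref{prop-ext} applies with $X=Q$ and
$A=\partial Q$. The extension it provides, continued by $P$ outside $Q$, belongs
to $\A(P,Q)$, since $\Om\cap\partial Q$ is piecewise smooth. It follows that
$\int\rho^2\,dA\ge\lambda$.

Let $\eps>0$, and let $\nu$ be given by Theorem~\ref{thm-ADS}, with $\lambda'$ so
close to $\lambda$ that $\lambda^2/\lambda'<\lambda+\eps$. By the
Jankov--von Neumann theorem (Kechris~\cite[Theorem~18.1]{Ke}) we may regard $\nu$
as a measure on $\{\ga\in\Gamma(Q):[P]_\ga>0\}$. Let $\pi$ be the restriction of
$\lambda\,d\nu/[P]_\ga$ to the set where $[P]_\ga>c$. If $c>0$ is small, then
$\pi$ is a plan such that
\[
  \int\beta^2\,dA<\lambda+\eps
  \quad\text{and}\quad
  \int[P]_\ga\,d\pi(\ga)>\lambda-\eps .
\]
Applying Lemma~\ref{lem-plan}\,\ref{p-div} to a minimizing sequence, we get
$\int_Q\langle\vec\beta,\nabla u\rangle\,dA>\lambda-\eps$. Therefore
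\[
  \int_Q|\vec\beta-\nabla u|^2\,dA<(\lambda+\eps)-2(\lambda-\eps)+\lambda=3\eps .
\]
By \eqref{eq-vpi} and (T3), $v=T_rv_\pi$ has the required property if $\eps$ and
$r$ are small.
\end{proof}

\section{Approximate weldings}
\label{sect-approx}

\begin{deff}\label{def-approx}
An \emph{approximate welding} of width $t\in\bigl(0,\frac12\bigr)$ is an
orientation-preserving homeomorphism $F:S\to\Ch$ which is conformal in
$S\setm N_t$ and satisfies $F(z)=z+O(1/z)$ as $z\to\infty$ in $\D^*$.

Let $w\in W^{1,2}(U\cap\Om)$ be continuous on an open set $U\subset S$. We say
that $F$ \emph{$\eta$-carries} $w$ if $t<\eta$ and there is a continuous
$W\in W^{1,2}_{\rm loc}(F(U))$ such that
\begin{equation}\label{eq-carry}
  \sup_U|W\circ F-w|
  +\biggl(\E(W\circ F-w,U\setm N_t)
  +\int_{F(U\cap N_t)}|\nabla W|^2\biggr)^{1/2}<\eta .
\end{equation}
\end{deff}

Functions in $\A$ are always considered with $U=S$. If $F$ $\eta$-carries
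$P\in\A$, then it clearly $(\eta+\|P-P'\|)$-carries $P'\in\A$. By the standard
estimate for univalent functions in $\{z:|z|>2\}$, we have
\begin{equation}\label{eq-4}
  |F|\le4\quad\text{in }\Om_+\cup N_{1/2}.
\end{equation}
Hence every sequence of approximate weldings with widths tending to zero has a
subsequence converging locally uniformly in $\Om$. The limit is conformal
in $\Om_-$, and either conformal or constant in $\Om_+$.

\begin{prop}\label{prop-approx}
Let $P\in\A$, let $v_1,\dots,v_l$ be flux functions on $U_1,\dots,U_l$, and let
$\eta>0$. Then there is an approximate welding which $\eta$-carries each of
$P,v_1,\dots,v_l$.
\end{prop}

\begin{proof}
By (T3) and the remark above, we may assume that $P=T_{r_0}P'$ with $P'\in\A_0$.
Put $w_0=P$, $U_0=S$ and $w_j=v_j=T_{r_j}v_{\pi_j}$ for $j\ge1$.

\emph{Step}~1. \emph{Each $w_j$ is the mean of a random function $\xi_j$.}
Let $c$ be uniformly distributed in $[-L,L]$, where $L>\sup|P'|$, and put
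\[
  \xi_0=T_{r_0}(2L\chi_{\{P'>c\}}-L)
  \quad\text{and}\quad Z_0=K\cap\{P'=c\}.
\]
For $j\ge1$, let $|\pi_j|$ be the total mass of $\pi_j$, let $\ga$ have the law
$\pi_j/|\pi_j|$, and put
\[
  \xi_j=|\pi_j|\,T_{r_j}\chi_{L_\ga}\quad\text{and}\quad Z_j=K\cap\ga .
\]
These functions are uniformly bounded and $\Ex\xi_j=w_j$. They have the following
properties.
\begin{enumerate}
\item\label{r-const} $\xi_j$ is constant near each point of
  $(K\cap\overline U_j)\setm Z_j$. This follows from (T1).
\item\label{r-beta} $\beta_j:=\Ex|\nabla\xi_j|\in L^2(U_j)$. Indeed, by (T2) and
  the coarea formula, $\beta_0\le CM|\nabla P'|$. For $j\ge1$, (T2) bounds
  $\beta_j$ in the same way by the maximal function of the barycentre of $\pi_j$.
\item\label{r-disj} A given point of $K$ almost surely lies outside $Z_j$. If
  $j\ne k$ and $Z_j$ and $Z_k$ are independent, then they are almost surely
  disjoint. For $j,k\ge1$ this is Lemma~\ref{lem-plan}\,\ref{p-avoid}. For $k=0$
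  it holds because $P'(Z_j)$ is a null set.
\end{enumerate}

\emph{Step}~2. \emph{Sampling.}
Choose $t<\min\bigl\{\eta,\frac12\bigr\}$ so small that
\[
  \sum_{j<k}\int_{N_t\cap U_j\cap U_k}\beta_j\beta_k\,dA<\frac{\eta^2}{16}.
\]
Take $m$ copies of each $(\xi_j,Z_j)$, all independent. Let $\bar\xi_j$ be the
average of the copies of $\xi_j$, and $\bar Z_j$ the union of the copies of
$Z_j$. By \ref{r-disj}, the compact sets $\bar Z_0,\dots,\bar Z_l$ are almost
surely pairwise disjoint. By independence and Markov's inequality,
\begin{equation}\label{eq-jac}
  \sum_{j<k}\int_{N_t\cap U_j\cap U_k}
  |\nabla\bar\xi_j|\,|\nabla\bar\xi_k|\,dA<\frac{\eta^2}{8}
\end{equation}
holds with probability at least $\frac12$, for every $m$.

By (T1), the gradients of $\xi_j$ are uniformly bounded outside $N_t$, so
$\E(\bar\xi_j-w_j,U_j\setm N_t)$ has expectation $O(1/m)$. By (T1),
\ref{r-const} and \ref{r-disj}, $\xi_j$ is almost surely continuous at any given
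point of $\overline U_j$. We can therefore cover $\overline U_j$ by finitely many
balls $B$ for which $\Ex\osc_{B\cap\Om}\xi_j$ is as small as we like. The law of
large numbers, applied to these oscillations and to the value at one point of
each $B\cap\Om$, shows that $\sup_{U_j\cap\Om}|\bar\xi_j-w_j|\to0$ in
probability.

For a large $m$ we can thus fix an outcome such that the sets $\bar Z_j$ are
pairwise disjoint, \eqref{eq-jac} holds, and for all $j$,
\begin{equation}\label{eq-lln}
  \sup_{U_j\cap\Om}|\bar\xi_j-w_j|<\frac\eta2
  \quad\text{and}\quad
  \E(\bar\xi_j-w_j,U_j\setm N_t)<\frac{\eta^2}{8}.
\end{equation}

\emph{Step}~3. \emph{Smoothing across the seam.}
By \ref{r-const}, there are pairwise disjoint open sets $V_j$, with
$\bar Z_j\subset V_j\subset N_t$, such that $\bar\xi_k$ is locally constant in
$V_j\cap U_k$ whenever $k\ne j$. Let $0\le\vartheta_j\le1$ be smooth on $S$,
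supported in $V_j$ and equal to $1$ near $\bar Z_j$. Put
\[
  w_j'=\vartheta_j\tilde w_j+(1-\vartheta_j)\bar\xi_j,
\]
where $\tilde w_j$ is smooth on $S$ and $\sup_{U_j}|\tilde w_j-w_j|<\eta/2$. Then
$w_j'$ is smooth near $\overline U_j$, and \eqref{eq-lln} holds also for $w_j'$.
If $j\ne k$, then at each point of $U_j\cap U_k\cap\Om$ the form
$dw_j'\wedge dw_k'$ either vanishes or equals $d\bar\xi_j\wedge d\bar\xi_k$. So
by \eqref{eq-jac},
\begin{equation}\label{eq-area}
  \sum_{j<k}\int_{N_t\cap U_j\cap U_k}|dw_j'\wedge dw_k'|<\frac{\eta^2}{8}.
\end{equation}

\emph{Step}~4. \emph{The conformal structure.}
For $\lambda>0$, consider the bounded measurable Riemannian metric
\[
  g_\lambda=\lambda g_0+\sum_{j=0}^l\chi_{U_j}(dw_j')^2\quad\text{on }N_t .
\]
By the Cauchy--Binet formula and dominated convergence, the limit of the
$g_\lambda$-area of $N_t$, as $\lambda\to0$, is at most the left-hand side of
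\eqref{eq-area}. Fix $\lambda$ so that this area is less than $\eta^2/8$. Since
$|dw_j'|_{g_\lambda}\le1$ in $N_t\cap U_j$, the Dirichlet integral of $w_j'$ over
this set, with respect to $g_\lambda$, is less than $\eta^2/8$.

Equip $N_t$ with the conformal structure of $g_\lambda$, and $S\setm N_t$ with
the given one. The resulting structure has bounded dilatation with respect to
$g_0$. The measurable Riemann mapping theorem (see
Astala--Iwaniec--Martin~\cite[Chapter~5]{AIM}) provides a quasiconformal map
$F:(S,g_0)\to\Ch$ which is conformal for this structure, and we normalize it as
in Definition~\ref{def-approx}. Then \eqref{eq-carry} holds for $w_j$ with
$W=w_j'\circ F^{-1}$.
\end{proof}

\section{Proofs of the characterizations}
\label{sect-proof}

The last ingredient says that carrying suitable functions forces an approximate
welding to have small oscillation near the seam. It is important that $P$ can be
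chosen close to a given function, as this allows us to iterate.

\begin{prop}\label{prop-small}
Assume that \eqref{eq-mod} holds, and let $P_0\in\A$ and $0<\eps<1$. Then there
are $P\in\A$ with $\|P-P_0\|<\eps$, finitely many flux functions $v_j$, and
$\eta>0$, such that every approximate welding $F$ which $\eta$-carries $P$ and
all $v_j$ satisfies
\[
  \diam F(\clB(x,\eta))<\eps\quad\text{for all }x\in K .
\]
\end{prop}

\begin{proof}
\emph{Step}~1. \emph{Boxes and peaks.}
Let $\kappa=\eps/5$ and $\sigma=\sqrt\eps/50$. Choose $b>0$ and divide the
annulus $R=\{se^{i\theta}:|s-1|\le b\}$ into an even number of boxes
\[
  Q_j=\{se^{i\theta}\in R:\theta_j\le\theta\le\theta_{j+1}\},
\]
indexed cyclically, in such a way that $R\subset N_{1/2}$,
$\E(P_0,R)<\sigma^2\kappa^2$ and $\osc_{Q_j}P_0<\kappa/8$. Put
$x_j=e^{i\theta_j}$ and $R_j=Q_{j-1}\cup Q_j$. By
Proposition~\ref{prop-cond}\,\ref{c-cut} there are $\phi_j\in\A$, with pairwise
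disjoint supports in $\interior R_j$, such that $0\le\phi_j\le1$, $\phi_j=1$ near
$x_j$ and $\sum_j\E(\phi_j)<\sigma^2$. Fix $0<b'<b$ so that $\phi_j=1$ on the
segment $\ell_j=\{sx_j:|s-1|\le b'\}$ for all $j$. Let
\[
  P_1=P_0+\kappa\sum_j(-1)^j\phi_j,
\]
and let $u_j$ be the solution in $Q_j$ with data $P_1$.

The set $\Om\cap\interior Q_j$ has two components. If $u_j$ were constant in one
of them, then $P_1$ would be constant on the part of its boundary lying in $\Om$,
contradicting $P_1(x_j)\ne P_1(x_{j+1})$. As $u_j$ is harmonic, it follows that
\begin{equation}\label{eq-nonconst}
  \E(u_j,B)>0\quad\text{for every disc }B\subset\Om\cap\interior Q_j .
\end{equation}

\emph{Step}~2. \emph{The candidates.}
For $n=1,2,\dots$, choose $P^n\in\A$ which agrees with $P_1$ outside
$\bigcup_j\interior Q_j$ and satisfies, for all $j$,
\[
  \E(P^n-u_j,Q_j)<n^{-2}\quad\text{and}\quad\E(P^n,Q_j)\le\E(P_1,Q_j).
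\]
By truncating the minimizing sequences, we can also arrange that
$P^n(Q_j)\subset P_1(Q_j)$. Then $\E(P^n,R)^{1/2}<2\sigma\kappa$ and
$\|P^n-P_0\|\le\frac98\kappa+3\sigma\kappa<\eps$.

Put $c_j=P_0(x_j)$. Since $P^n=P_1$ on the boundaries of the boxes, and
neighbouring peaks have opposite signs, we have
\begin{equation}\label{eq-peak}
  (-1)^j(P^n-c_j)<\tfrac18\kappa\ \text{ on }\partial R_j
  \quad\text{and}\quad
  (-1)^j(P^n-c_j)>\tfrac78\kappa\ \text{ on }\ell_j .
\end{equation}
Choose $0<a_n<\min\{1/n,b-b'\}$ so small that the second inequality holds on
\[
  Y_j^n=\{se^{i\theta}:|s-1|\le b',\ |\theta-\theta_j|\le a_n\}\subset R_j
\]
for all $j$, and let
\[
  U_j^n=\bigl\{se^{i\theta}:|s-1|<b-\tfrac12a_n,\
  \theta_j+\tfrac12a_n<\theta<\theta_{j+1}-\tfrac12a_n\bigr\}.
\]
By Proposition~\ref{prop-conj} there are flux functions $v_j^n$ on $U_j^n$ such
that $\|\nabla v_j^n-i\nabla u_j\|_{L^2(U_j^n)}<1/n$. The open sets $U_j^n$ and
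$\interior Y_j^n$ cover $K$. We can therefore choose
$0<\eta_n<\min\{1/n,\sigma\kappa\}$ so that each ball $\clB(x,\eta_n)$, $x\in K$,
either lies in some $Y_j^n$, or lies in some $U_j^n$ and both $P^n$ and $v_j^n$
oscillate by less than $1/n$ on it.

We shall show that $P^n$, $\{v_j^n\}_j$ and $\eta_n$ have the required property
for some~$n$. Assume not. Then for every $n$ there are an approximate welding
$F_n$, which $\eta_n$-carries these functions, and $y_n\in K$ such that the
continuum $Z_n=F_n(\clB(y_n,\eta_n))$ has diameter at least $\eps$. Let $W^n$ and
$W_j^n$ be the functions corresponding to $P^n$ and $v_j^n$ in \eqref{eq-carry}.

\emph{Step}~3. \emph{The peaks have small images.}
Let
\[
  \Psi=\frac2\kappa\Bigl((-1)^j(W^n-c_j)-\frac\kappa4\Bigr)_+
  \quad\text{in }F_n(R_j),
\]
and $\Psi=0$ elsewhere. By \eqref{eq-peak} and since $\eta_n<\kappa/8$, this is a
continuous function in $W^{1,2}(\C)$ with $\Psi\ge1$ on $F_n(Y_j^n)$. By
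\eqref{eq-4} it vanishes outside $\clB(0,4)$, and by \eqref{eq-carry},
\[
  \|\nabla\Psi\|_{L^2(\C)}\le\frac2\kappa(\E(P^n,R)^{1/2}+\eta_n)\le6\sigma .
\]
On almost every line, in a given direction, which meets $F_n(Y_j^n)$, the
integral of $|\nabla\Psi|^2$ is at least $\frac18$. As $F_n(Y_j^n)$ is connected,
Fubini's theorem yields
\begin{equation}\label{eq-Y}
  \diam F_n(Y_j^n)\le288\sigma^2<\eps/8 .
\end{equation}

Consequently $\clB(y_n,\eta_n)\subset U_j^n$ for some $j$. Passing to a
subsequence, we may assume that $j$ does not depend on $n$. Let $V_n=F_n(U_j^n)$
and $G_n=W^n+iW_j^n-z_n$, where the constant $z_n$ is chosen so that $G_n$
vanishes at some point of $Z_n\subset V_n$. From \eqref{eq-carry}, conformal
invariance and the choices in Step~2 we see that
\begin{equation}\label{eq-G}
  \sup_{Z_n}|G_n|\to0,\quad
  \int_{V_n}|\bar\partial G_n|^2\to0
  \quad\text{and}\quad
  \sup_n\int_{V_n}|\nabla G_n|^2<\infty .
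\end{equation}

\emph{Step}~4. \emph{The limit domain.}
Passing to a further subsequence, we may assume that $F_n\to F$ locally uniformly
in $\Om$, and that $Z_n$, $F_n(Y_j^n)$ and $F_n(Y_{j+1}^n)$ converge in the
Hausdorff metric. Let $Z=\lim_nZ_n$. By \eqref{eq-Y}, the other two limits lie in
closed discs $\Delta_1$ and $\Delta_2$ of radius $\eps/8$. The sets
\[
  \alpha_\pm=\{se^{i\theta}\in\partial Q_j\cap\Om_\pm:|s-1|\ge b'\}
\]
are compact subsets of $\Om_\pm$, and all limit points of $\partial V_n$ belong to
\[
  \Lambda=\Delta_1\cup\Delta_2\cup F(\alpha_+)\cup F(\alpha_-).
\]
If $F$ is constant in $\Om_+$, then $F(\alpha_+)\subset\Delta_1$, because
$\alpha_+$ meets $\ell_j$. If $F$ is conformal in $\Om_\pm$, then
$Z\cap F(\Om_\pm)=\varnothing$. Indeed, each point of $F(\Om_\pm)$ then has a
neighbourhood which for large $n$ is covered by the image under $F_n$ of a fixed
compact subset of $\Om_\pm$.

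Since $Z$ is connected and $\diam Z\ge\eps$, there is
$\zeta\in Z\setm(\Delta_1\cup\Delta_2)$. By the above, $\zeta\notin\Lambda$. Let
$V$ be the component of $\C\setm\Lambda$ containing $\zeta$. A compact connected
neighbourhood of $\zeta$ in $V$ meets $Z_n$ and misses $\partial V_n$ for
large~$n$. Hence every compact subset of $V$ lies in $V_n$ for large $n$. In
particular $V$ is bounded, by \eqref{eq-4}.

As $\C\setm(\Delta_1\cup\Delta_2)$ is connected and unbounded, $\partial V$
contains a point outside $\Delta_1\cup\Delta_2$. This point lies in
$F(\alpha_\pm)$ for a side on which $F$ is conformal. So there is a disc
$B\Subset V\cap F(\Om_\pm)$. For large $n$, the sets $F_n^{-1}(B)\subset U_j^n$
contain a fixed disc $B'\Subset\Om$. By \eqref{eq-carry} and
\eqref{eq-nonconst},
\begin{equation}\label{eq-lower}
  \liminf_{n\to\infty}\int_B|\nabla G_n|^2\ge\E(u_j,B')>0 .
\end{equation}

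\emph{Step}~5. \emph{The contradiction.}
Let $\psi_n$ be the Cauchy transform of $\chi_{V_n}\bar\partial G_n$. By
\eqref{eq-G}, $\psi_n\to0$ in $W^{1,2}_{\rm loc}(\C)$. By Weyl's lemma,
$H_n=G_n-\psi_n$ is holomorphic in $V_n$, and thus $\psi_n$ is continuous there.
Moreover, $H_n'$ is bounded in $L^2(V_n)$.

Along a subsequence, $\psi_n\to0$ uniformly on almost every small circle centred
at~$\zeta$. Each such circle meets $Z_n$ for large $n$, and $G_n\to0$ uniformly
on $Z_n$. It follows that a subsequence of $H_n$ converges locally uniformly in
$V$ to a holomorphic function which has a zero on almost every small circle
centred at $\zeta$. This function vanishes identically. Hence $\nabla G_n\to0$ in
$L^2(B)$ along a subsequence, which contradicts \eqref{eq-lower}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm-main} and~\ref{thm-mod}]
By Proposition~\ref{prop-cond}, it suffices to show that $h$ is a conformal
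welding if \eqref{eq-mod} holds.

Let $P_0=0$ and $\eta_0=1$. For $k=1,2,\dots$, apply
Proposition~\ref{prop-small} to $P_{k-1}$ with $\eps=\eta_{k-1}/4$. This gives
$P_k\in\A$, a finite set $\mathcal V_k$ of flux functions, and $\eta_k>0$, which
we may decrease so that $\eta_k\le\eta_{k-1}/4$. Then $\|P_n-P_k\|\le\eta_k/3$
for $n\ge k$.

By Proposition~\ref{prop-approx} there is an approximate welding $F_n$ which
$\frac12\eta_n$-carries $P_n$ and all functions in
$\mathcal V_1\cup\dots\cup\mathcal V_n$. For $k\le n$ it $\eta_k$-carries $P_k$
and all functions in $\mathcal V_k$. Hence
\[
  \diam F_n(\clB(x,\eta_k))<4^{-k}
  \quad\text{for all }x\in K\text{ and }n\ge k .
\]
A subsequence of $F_n$ converges locally uniformly in $\Om$, and by this estimate
it converges uniformly on $S$. The limit $F:S\to\Ch$ is continuous, and conformal
in~$\Om_-$. By the reflection principle, $F$ is not constant on any subarc of
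$K$. In particular it is not constant in $\Om_+$, and is thus conformal there.

Let $y\in\Ch$ and let $\delta_n$ be the uniform distance between $F_n$ and $F$ in
the spherical metric. The continua $F_n^{-1}(\clB(y,\delta_n))$ contain
$F^{-1}(y)$, and their Hausdorff limits are contained in $F^{-1}(y)$. So
$F^{-1}(y)$ is nonempty and connected. If it meets $\Om$, then it has an isolated
point and is a singleton. Otherwise it is a connected subset of $K$ containing no
arc, and is again a singleton. Thus $F$ is a homeomorphism which is conformal
in~$\Om$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-local}]
It is enough to verify \eqref{eq-cap} for small arcs $I\ni x$, so we may assume
that $h=h_0$ on $I$ for a conformal welding $h_0$. If $\phi=0$ outside $I$, then
$\phi\circ h^{-1}=\phi\circ h_0^{-1}$. Now apply Theorem~\ref{thm-main}, first to
$h_0$ and then to $h$.
\end{proof}

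The following example shows how the criterion detects the singular weldings found
by Bishop~\cite{Bi07}.

\begin{example}
Assume that $h$ is \emph{log-singular}, i.e.\ that there is a Borel set
$E\subset\T$ such that both $E$ and $h(\T\setm E)$ have zero logarithmic
capacity. Let $\ga$ be a countably crossing arc which meets both $\Om_+$ and
$\Om_-$. The closures of $\ga^{-1}(\Om_\pm)$ cover $[0,1]$, so their intersection
is a nonempty countable compact set. At an isolated point $t$ of this set, $\ga$
passes from one closed disc to the other. Hence $\ga$ has either a subarc in
$\overline\D$ ending in $E$, or a subarc in $\overline{\D^*}$ ending in
$h(\T\setm E)$.

The nonconstant curves meeting a planar set of zero capacity have zero modulus,
see Bj\"orn--Bj\"orn~\cite[Proposition~1.48]{BB}. So almost every countably
crossing arc stays in one closed disc, and \eqref{eq-mod} follows from the
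corresponding fact in a single disc. Theorem~\ref{thm-mod} thus recovers the
existence part of Bishop's theorem.
\end{example}

\begin{problem}
Can \eqref{eq-mod} be replaced by the requirement that, for every $x\in K$, the
nonconstant countably crossing curves through $x$ have zero modulus? Our
concatenation argument depends on Lemma~\ref{lem-rho0}, which we have only
derived from \eqref{eq-mod}.
\end{problem}

\end{document}
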